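\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\lip}{lip}
\newcommand{\C}{\mathcal{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\rev}{\mathrm{rev}}
\let\le\leqslant
\let\ge\geqslant

\title{Tight bounds for long induced paths in sparse graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a graph with a path of order $n$ and no $K_{t,t}$ subgraph. How long an induced path must $G$ contain? The best known bounds were $\Omega(\log\log n/\log\log\log n)$ and, for $t\ge 3$, $O(\log\log n\cdot\log\log\log n)$. We improve both. For every $t\ge 2$ and all large $n$, the answer is
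\[
\tfrac1t\cdot\log\log n\cdot 2^{\sqrt{2\log\log\log\log n}}
\]
up to an absolute constant factor. The same formula, with $d$ in place of $t$, holds for $d$-degenerate graphs for every $d\ge 2$. This determines the order of magnitude in problems of Galvin, Rival, and Sands (1982) and of Ne\v{s}et\v{r}il and Ossona de Mendez (2012).
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the optimal bound in the following theorem of Galvin, Rival, and Sands. We call a graph \emph{$K_{t,t}$-free} if it has no $K_{t,t}$ subgraph, induced or not.

\begin{theorem}[\cite{GRS}]\label{th:grs}
For fixed $t$, every $K_{t,t}$-free graph with a path of order $n$ has an induced path whose order tends to infinity with $n$.
\end{theorem}

For a graph class $\C$, let $f_\C(n)$ be the largest integer $k$ such that all graphs of $\C$ with a path of order $n$ have an induced path of order $k$. Recall that a graph is \emph{$d$-degenerate} if each of its subgraphs has minimum degree at most $d$. Such a graph is $K_{d+1,d+1}$-free. The first half of the next question goes back to \cite{GRS}, and the second half is Problem~6.1 in \cite{NO}.

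\begin{question}\label{question}
How fast does $f_\C$ grow when $\C$ is the class of $K_{t,t}$-free graphs, and when it is the class of $d$-degenerate graphs?
\end{question}

We write $\log^{(i)}$ for the $i$-fold iterated binary logarithm. For $K_{t,t}$-free graphs, the argument of \cite{GRS} gives a power of $\log^{(3)}n$. Duron, Esperet, and Raymond \cite{DER} raised this to $(\log^{(2)}n)^{1/5-o(1)}$. Hunter, Milojevi\'c, Sudakov, and Tomon \cite{HMST} then obtained $\Omega(\log^{(2)}n/\log^{(3)}n)$. For $d$-degenerate graphs, Ne\v{s}et\v{r}il and Ossona de Mendez \cite{NO} proved the lower bound $\log^{(2)}n/\log(d+1)$.

In the other direction, Defrain and Raymond \cite{DR} found $2$-degenerate graphs with a path of order $n$ whose induced paths have order $O((\log^{(2)}n)^2)$. Cou\"etoux, Defrain, and Raymond \cite{CDR} reduced this to $O(\log^{(2)}n\cdot\log^{(3)}n)$.

These results make $\log^{(2)}n$ the natural guess for Question~\ref{question}. We show that the true order of magnitude is slightly larger. Let
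\[
\Phi(n)=\log^{(2)}n\cdot 2^{\sqrt{2\log^{(4)}n}}.
\]

\begin{theorem}\label{th:main}
There is an absolute constant $c_1>0$ such that, for every $t\ge2$ and every $n$ large enough in terms of $t$, each $K_{t,t}$-free graph with a path of order $n$ has an induced path of order at least $c_1\Phi(n)/t$.
\end{theorem}

This is best possible, including the dependence on $t$.

\begin{theorem}\label{th:upper}
There is an absolute constant $c_2$ such that the following holds for all $g\ge3$ and $d\ge 2$, and every $n$ large enough in terms of $d$.
\begin{enumerate}
\item Some $2$-degenerate graph of girth at least $g$ has a path of order $n$ and no induced path of order more than $c_2\,g\,\Phi(n)$.
\item Some $d$-degenerate graph has a path of order $n$ and no induced path of order more than $c_2\Phi(n)/d$.
\end{enumerate}
\end{theorem}

Graphs of girth at least $5$ are $K_{2,2}$-free, so the two theorems answer Question~\ref{question} in its whole range.

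\begin{corollary}\label{cor:tight}
Let $t\ge2$, and let $\C$ be the class of $K_{t,t}$-free graphs or the class of $t$-degenerate graphs. Then $f_\C(n)=\Theta(\Phi(n)/t)$ for $n$ large enough in terms of $t$, with absolute implied constants.
\end{corollary}

A hereditary class that excludes no $K_{t,t}$ as a subgraph contains, by Ramsey's theorem, all complete graphs or all complete bipartite graphs. We thus get the optimal form of a dichotomy from \cite{DER}.

\begin{corollary}
Every hereditary class $\C$ satisfies $f_\C(n)=O(1)$ or $f_\C(n)=\Omega(\Phi(n))$.
\end{corollary}

\subsection*{Methods}
The lower bound begins with two passes along the path, one in each direction, as does the argument of \cite{NO} (see also \cite{HMST}). The new ingredient is a structure that we call a comb. It allows an induced path to go back and forth many times, each time in a different branch of a tree.

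The upper bound uses the framework of \cite{DR,CDR}: a binary tree with nested zones and additional edges called ribs, which is then blown up to create a long path. The idea of placing the ribs according to a word in which subwords are repeated comes from \cite{CDR}. We use a shorter word and wider zones, and we give a new analysis.

Both proofs lead to the problem of minimizing $\sum_{e<c}r_e2^{c-e}$ when $\prod_{e<c}r_e$ is about $\log^{(3)}n$. This is the source of the exponent $\sqrt{2\log^{(4)}n}$.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} fixes notation. We prove Theorem~\ref{th:main} in Section~\ref{sec:lower} and Theorem~\ref{th:upper} in Section~\ref{sec:upper}. These two sections are independent, and each has its own parameters. Section~\ref{sec:open} lists some remaining questions.

\section{Preliminaries}\label{sec:prelim}

The \emph{order} $|P|$ of a path $P$ is its number of vertices, and $\lip(G)$ is the largest order of an induced path in $G$. Two vertex sets are \emph{anticomplete} if they are disjoint and no edge joins them. We write $[q]=\{1,\dots,q\}$.

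In a graph with a linear order on its vertices, an \emph{interval} is a set of consecutive vertices, and $A<B$ means that all of $A$ precedes all of $B$. A path is \emph{increasing} if it follows the order. A shortest increasing path between two given vertices is induced.

For a string $p$, we write $p|i$ for its prefix of length $i$. A \emph{factor} of a word $W$ is a sequence of consecutive letters of $W$, and $W^\rev$ is $W$ read backwards.

We need one classical result.

\begin{theorem}[K\H{o}v\'ari, S\'os, and Tur\'an \cite{KST}]\label{th:kst}
A $K_{t,t}$-free graph on $\nu$ vertices has at most $t\nu^{2-1/t}$ edges.
\end{theorem}

\section{Proof of Theorem~\ref{th:main}}\label{sec:lower}

Fix $t\ge2$ and let $n$ be large. Put $\ell=\log^{(2)}n$ and $\lambda=\log^{(4)}n$, and let $k=2^\kappa$ be the largest power of two with
\[
k\le 10^{-5}\,\ell\,2^{\sqrt{2\lambda}}/t .
\]
Note that $\kappa=(1+o(1))2^\lambda$, so $2^{O(\sqrt\lambda)}=\kappa^{o(1)}$.

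Let $G$ be a $K_{t,t}$-free graph with a path of order $n$. We delete the vertices outside this path and order the others along it. We assume that $\lip(G)\le k$ and derive a contradiction.

\subsection{Unfoldings and combs}

Let $H$ be an ordered graph whose vertex set is divided into non-empty intervals $L_1<\dots<L_m$, called \emph{layers}. For $v\in L_j$ and $\omega\in\{0,1\}^{m-1}$, write $v^\omega=(v,\omega|(j-1))$. The \emph{unfolding} $\widehat H$ has these pairs as vertices. Its edges are the pairs $u^\omega v^\omega$ with $uv\in E(H)$ and $\omega\in\{0,1\}^{m-1}$. In other words, $\widehat H$ branches into two after each layer, and every branch induces a copy of $H$.

Our first aim is to find a large unfolding in $G$.

\begin{lemma}\label{lem:paths}
Let $B,m\ge1$. Every interval of $G$ with at least $(8kB)^{km}$ vertices contains disjoint increasing induced paths $P_\alpha$, indexed by the strings $\alpha$ over $[B]$ of length less than $m$, with the following properties. The path $P_\emptyset$ starts at the first vertex of the interval. For all $\alpha$ of length less than $m-1$ and all $i\in[B]$, the last vertex of $P_\alpha$ precedes and is adjacent to the first vertex of $P_{\alpha i}$.
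\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=1$ being trivial. Let $\Delta=4kB$. After its first vertex $v$, the interval contains $\Delta^k$ disjoint intervals with $(8kB)^{k(m-1)}$ vertices each. Call their first vertices \emph{terminals}.

Run a breadth-first search from $v$ along increasing edges, and let $S$ be the union of the paths of the search tree from $v$ to the terminals. These paths are induced, so they have order at most $k$. Since $|S|\ge\Delta^k$, some vertex $u$ has at least $\Delta$ children in $S$. Let $P_\emptyset$ be the path of $S$ from $v$ to $u$. Take paths $R_1,\dots,R_\Delta$ of $S$ from distinct children of $u$ down to terminals, and let $I_1,\dots,I_\Delta$ be the intervals of these terminals. As $R_i$ is increasing, it meets $I_i$ only in its terminal.

Discard the at most $k$ indices $i$ for which $I_i$ meets $P_\emptyset$. Say that distinct indices $i,j$ conflict if $R_i$ meets $I_j$ or $R_j$ meets $I_i$. The conflict graph is $2k$-degenerate, so it has an independent set of size at least $(\Delta-k)/(2k+1)\ge B$. For $B$ indices $i$ in this set, apply the induction hypothesis to $I_i$. Prepend $R_i$ to the path indexed by the empty string, and shorten the result to an increasing induced path with the same ends. Together with $P_\emptyset$, these $B$ families are as required.
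\end{proof}

\begin{lemma}\label{lem:unfold}
The graph $G$ contains an induced copy of $\widehat H$ for some ordered graph $H$ with $m=\lfloor(\log n)^{1/4}\rfloor$ layers, each of size at most $k$. Moreover, consecutive vertices of $H$ are adjacent, and every vertex of $H$ has at most $t$ smaller neighbors.
\end{lemma}

\begin{proof}
Let $q=2^{(km)^2}$. Since $(km)^3=o(\log n)$, Lemma~\ref{lem:paths} applies to $G$ with $B=q^2$. Color each string $\alpha$ of length $m-1$ by the isomorphism type of the ordered graph induced by the paths $P_{\alpha|0},\dots,P_{\alpha|(m-1)}$, taking these paths as layers. There are at most $k^m2^{\binom{km}2}\le q$ colors.

By decreasing length, give each shorter string a color shared by $q$ of its $q^2$ children, and keep only these children. After renaming, we have paths indexed by strings over $[q]$, and all strings of length $m-1$ have the same color $H$.

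A vertex of $H$ has at most one smaller neighbor in its own layer. If it had $t$ neighbors in earlier layers, then its copies in $t$ sibling paths would have $t$ common neighbors in $G$. Hence it has at most $t$ smaller neighbors.

It remains to avoid edges between different branches. Map the binary strings of length less than $m$ to strings over $[q]$ as follows: $\varphi(\emptyset)=\emptyset$, and $\varphi(\alpha a)$ is $\varphi(\alpha)$ followed by an independent uniform element of $[q]$. Consider $\alpha,\beta$ such that neither is a prefix of the other, and reveal all random choices except the last digits of $\varphi(\alpha)$ and $\varphi(\beta)$. The candidates for $P_{\varphi(\alpha)}$ and $P_{\varphi(\beta)}$ cover at most $2kq$ vertices. By Theorem~\ref{th:kst}, these two paths fail to be anticomplete with probability at most
\[
\frac1q+\frac{2t(2kq)^{2-1/t}}{q^2}<4^{-m}.
\]
There are fewer than $4^m$ pairs $\alpha,\beta$, so for some $\varphi$ no pair fails. The paths $P_{\varphi(\alpha)}$ then induce $\widehat H$.
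\end{proof}

We fix this graph $H$. Note that $\lip(H)\le\lip(\widehat H)\le k$.

A \emph{comb} in $H$ consists of an induced path $I$ and pairwise anticomplete increasing induced paths $A_1<\dots<A_M<I$ such that:
\begin{itemize}
\item the first two vertices of each $A_j$ lie in different layers;
\item the last vertex of $A_j$ has a neighbor in $I$, and no other vertex of $A_j$ does;
\item there are disjoint subpaths $I_1,\dots,I_M$ of $I$, in any order along $I$, such that $I_j$ contains all neighbors of $A_j$ in $I$.
\end{itemize}

\begin{lemma}\label{lem:comb}
If $H$ contains such a comb, then $\lip(\widehat H)\ge\sum_j(2|A_j|-1)$.
\end{lemma}

\begin{proof}
Renumber so that $I_1,\dots,I_M$ appear in this order along $I$. Let $a_j$ be the last vertex of $A_j$, and let $d_j$ be the index of the layer containing its first vertex. The numbers $d_j$ are distinct. All other vertices of $A_j$, and all vertices of $I$, lie in layers of index greater than $d_j$.

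Let $F_j$ be the subpath of $I$ from the last neighbor of $a_j$ to the first neighbor of $a_{j+1}$. Exactly two edges join $F_j$ to $A_1\cup\dots\cup A_M$, and they join the ends of $F_j$ to $a_j$ and $a_{j+1}$.

Let $\omega_0$ be the zero string, and obtain $\omega_j$ from $\omega_{j-1}$ by flipping digit $d_j$. For $j=1,\dots,M$, follow $A_j^{\omega_{j-1}}$ backwards, then $A_j^{\omega_j}$ forwards, and then $F_j^{\omega_j}$ if $j<M$.

We claim that this is an induced path. The two copies of $A_j$ share their first vertex and are otherwise anticomplete, because their strings differ in digit $d_j$. For the same reason, $F_j^{\omega_j}$ is anticomplete to $a_j^{\omega_{j-1}}$, to $a_{j+1}^{\omega_{j+1}}$, and to $F_i^{\omega_i}$ for $i\ne j$. All other required non-adjacencies already hold in $H$.
\end{proof}

\subsection{A tree of induced paths}

We define a rooted spanning tree $\Gamma$ of $H$, together with an interval $D(v)$ ending at $v$ for each vertex $v$. The root is the last vertex of $H$, and its interval is $V(H)$. The children of $v$ are its neighbors in $D(v)$. Their intervals are obtained by cutting $D(v)\setminus\{v\}$ just after each child. This is possible because the predecessor of $v$ is a child whenever $|D(v)|>1$.

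Thus $D(v)$ consists of $v$ and its descendants, and $v$ has at most $t$ children. The only descendants adjacent to $v$ in $H$ are its children. So the path of $\Gamma$ from any vertex to the root is an increasing induced path of $H$, and has order at most $k$.

Let $w=\lfloor\ell/(30\sqrt\lambda)\rfloor$.

\begin{lemma}\label{lem:binary}
There are vertices $b_\alpha$, indexed by the binary strings of length at most $w$, such that for every $\alpha$ of length less than $w$:
\begin{enumerate}
\item $b_{\alpha0}\in D(u)$ and $b_{\alpha1}\in D(u')$ for some children $u<u'$ of $b_\alpha$;
\item neither $b_{\alpha0}$ nor $b_{\alpha1}$ lies in the layer of $b_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the standard count of trees of bounded Strahler number. Let $\sigma(v)$ be the largest $s$ such that $D(v)$ contains a family satisfying (1), indexed by the strings of length at most $s$. At most one child $u$ of $v$ has $\sigma(u)=\sigma(v)$.

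Suppose that $\sigma\le s:=3w$ at the root. A vertex is determined by its depth in $\Gamma$, the steps at which $\sigma$ decreases on the way to it from the root, and the child taken at each of these steps. Hence
\[
m\le|V(H)|\le k\sum_{j\le s}\binom kjt^j\le k\Big(\frac{3tk}s\Big)^s\le k\,2^{2\sqrt\lambda\,s}\le k\,2^{\ell/5}.
\]
This contradicts $m=\lfloor2^{\ell/4}\rfloor$.

So there is a family $(b'_\alpha)$ satisfying (1), indexed by the strings of length at most $3w$. Put $b_{a_1a_2\dots a_j}=b'_{a_10a_20\dots a_j0}$. This family also satisfies (1). For each $\alpha$ and $a$, we have $b_\alpha=b'_\beta$ and $b_{\alpha a}=b'_{\beta a0}$ for some $\beta$. The interval $D(b'_{\beta a1})$ lies between these two vertices and has at least $2^w>k$ elements, which gives (2).
\end{proof}

\subsection{Choosing a scale}

The path $I$ of our comb will be part of a branch of $\Gamma$, and the paths $A_j$ will lie in subtrees hanging from this branch. The next two lemmas concern the sets of places where these subtrees have neighbors on the branch. Let
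\[
N=\frac{6tk}w\le\frac{\sqrt\lambda\,2^{\sqrt{2\lambda}}}{500},\qquad z_0=\lceil5\log\kappa\rceil,\qquad Y=\lfloor\kappa/10\rfloor .
\]
In particular, $N=\kappa^{o(1)}$.

For $0\le y\le\kappa$, divide $\{0,\dots,k-1\}$ into $2^y$ equal intervals, called \emph{$y$-cells}. Given a set $O\subseteq\{0,\dots,k-1\}$ and $y\le y'$, we say that $o\in O$ is \emph{$(y,y')$-isolated} if every element of $O$ in the $y$-cell of $o$ lies in the $y'$-cell of $o$.

\begin{lemma}\label{lem:scale}
Let $\eta\in O\subseteq\{0,\dots,k-1\}$ with $|O|\le N$. There are $o\in O$ and integers $z_0\le z\le y$ with $y+5z\le Y$ such that $o$ is $(z,y+5z)$-isolated and $\eta$ is $(y,y+5z)$-isolated.
\end{lemma}

\begin{proof}
Suppose not. Given $z_e<Y$, let $z_{e+1}$ be the least integer $z\in(z_e,Y)$ such that no element of $O$ is $(z_e,z)$-isolated, or $Y$ if there is no such integer. This defines $z_0<\dots<z_c=Y$. Put $r_e=z_{e+1}/z_e$.

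For $e\le c-2$, every $z_e$-cell meeting $O$ contains two $z_{e+1}$-cells meeting $O$. Hence, for every $e\le c$, each $z_e$-cell meeting $O$ contains at least $2^{c-1-e}$ of its elements. In particular, $2^c\le2|O|$.

Fix $e<c$. Some element of $O$ is $(z_e,z_{e+1}-1)$-isolated. Consider the values $y=z_e,6z_e,11z_e,\dots$ with $y+5z_e<z_{e+1}$. There are at least $r_e/5-2$ of them. For each, our assumption implies that $\eta$ is not $(y,y+5z_e)$-isolated. So the difference between the $y$-cell and the $(y+5z_e)$-cell of $\eta$ meets $O$. This difference is a union of $z_{e+1}$-cells, so it contains at least $2^{c-2-e}$ elements of $O$.

These differences are pairwise disjoint as $e$ and $y$ vary. Therefore
\[
|O|\ge\sum_{e<c}\Big(\frac{r_e}5-2\Big)2^{c-2-e}\ge\frac15\sum_{e<c}r_e2^{c-2-e}-2|O| .
\]
Let $\Lambda=\log(Y/z_0)$, so that $\prod_er_e=2^\Lambda$. The inequality of arithmetic and geometric means gives
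\[
15|O|\ge c\,2^{\Lambda/c+c/2-3/2}\ge2^{-5/2}\sqrt\Lambda\,2^{\sqrt{2\Lambda}} .
\]
For the last step, use $\Lambda/c+c/2\ge\sqrt{2\Lambda}$ if $c\ge\sqrt\Lambda/2$, and $\Lambda/c\ge2\sqrt\Lambda$ otherwise. Finally $\Lambda=\lambda-O(\log\lambda)$, so $\sqrt{2\Lambda}=\sqrt{2\lambda}-o(1)$. We get $|O|\ge\sqrt\lambda\,2^{\sqrt{2\lambda}}/100>N$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:select}
Let $0\le\eta(0)<\dots<\eta(w)<k$ be integers, and let $\I\subseteq\{0,\dots,w\}$ with $|\I|\ge w/6$. For $i\in\I$, let $O_i\subseteq\{0,\dots,k-1\}$ satisfy $\eta(i)\in O_i$ and $|O_i|\le N$. Assume that every integer lies in at most $t$ of the sets $O_i$.

Then there are integers $M\le k^{1/10}$ and $x\ge\sqrt k$ with $Mx>k$, subsets $C_1<\dots<C_M$ of $\I\cap[0,w-x]$ of size at least $\sqrt k$ each, an interval $J$, and disjoint subintervals $J_1,\dots,J_M$ of $J$, such that:
\begin{enumerate}
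\item if $i\in C_j$, then $\emptyset\ne O_i\cap J\subseteq J_j$;
\item if $i\in C_{j'}$ and $j'<j$, then $O_i$ is disjoint from $[\eta(\min C_j),\eta(\max C_j+x)]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\I|\ge k/\kappa$. Apply Lemma~\ref{lem:scale} to $O_i$ and $\eta(i)$ for each $i$, and let $o_i$ be the element it provides. At least $k/\kappa^3$ indices get the same values of $z$ and $y$. At least $k2^{-z}/\kappa^3$ of these have $o_i$ in the same $z$-cell $J$. We keep only those indices, and put
\[
y'=y+5z,\qquad x=k2^{-y-2z}\ge k^{9/10}.
\]
We now discard indices in three steps.

First, select each $y$-cell independently with probability $1/(2N)$. Keep $i$ if the cell of $\eta(i)$ is selected and no other selected cell meets $O_i$. This has probability at least $1/(4N)\ge1/\kappa$. So for some selection we keep at least $k2^{-z}/\kappa^4\ge4k2^{-2z}$ indices.

Second, discard $i$ unless $i+x\le w$ and $\eta(i+x)$ lies in the $y$-cell of $\eta(i)$. This removes at most $x$ indices for each $y$-cell, and so at most $k2^{-2z}$ in total.

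Third, put two indices in the same \emph{class} if they agree on both the $y'$-cell of $\eta(i)$ and the $y'$-cell of $o_i$. We call these the first and second cell of the class. Discard the classes with fewer than $\sqrt k$ elements. This removes at most $2^{2Y}\sqrt k\le k^{7/10}\le k2^{-2z}$ indices.

At least $2k2^{-2z}$ indices remain. Take a maximal family of classes $C_1,\dots,C_M$ with distinct first cells and distinct second cells, sorted by first cell. Then $M\le2^{y'}\le k^{1/10}$. A given $y'$-cell contains $\eta(i)$ for at most $k2^{-y'}$ indices $i$, and contains $o_i$ for at most $tk2^{-y'}$ indices. By maximality, $M(t+1)k2^{-y'}\ge2k2^{-2z}$. Hence $Mx\ge k2^z/t>k$.

Let $J_j$ be the second cell of $C_j$. Item (1) holds because $o_i$ is $(z,y')$-isolated in $O_i$. The interval in (2) lies in one selected $y$-cell. If this cell does not contain $\eta(i)$, then it is disjoint from $O_i$. Otherwise, as $\eta(i)$ is $(y,y')$-isolated, the elements of $O_i$ in this cell lie in the first cell of $C_{j'}$, and so they are smaller than $\eta(\min C_j)$.
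\end{proof}

\subsection{Concluding the proof}

Lemma~\ref{lem:select} will give non-adjacencies along one branch of $\Gamma$. We need them along other branches too, so we choose the first branch to be typical in the following sense.

Let $h=\lceil\log N\rceil+2$, so that $N<2^{h-1}$ and $2^h\le\kappa$. For $p\in\{0,1\}^w$, let $Q_p[r,r']$ be the path of $\Gamma$ between $b_{p|r}$ and $b_{p|r'}$, and let $Q_p=Q_p[0,w]$. For $\alpha$ of length at most $w-h$ and $\gamma\in\{0,1\}^h$, let $R(\alpha,\gamma)$ be the path of $\Gamma$ from $b_{\alpha\gamma}$ to $b_\alpha$, with $b_\alpha$ removed. Put
\[
S(\alpha,\gamma)=R(\alpha,\gamma)\cup D(b_{\alpha\gamma}).
\]

A \emph{test} is a triple $(r,r',F)$, where $0\le r\le r'\le w$ and $F$ is a set of at most $k^{1/10}$ pairs $(i,\gamma)$ with $0\le i\le w-h$ and $\gamma\in\{0,1\}^h$. A string $p\in\{0,1\}^w$ \emph{passes} the test if, for all $(i,\gamma)\in F$, no edge of $H$ joins $S(p|i,\gamma)$ to $Q_p[r,r']$. A string $\alpha$ of length at most $w-h$ is \emph{deficient} for the test if there is $\gamma\in\{0,1\}^h$ such that no extension of $\alpha\gamma$ passes it.

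\begin{lemma}\label{lem:typical}
Some $p\in\{0,1\}^w$ has at least $w/3$ ones among its first $w-h$ digits, and has fewer than $\sqrt k$ deficient prefixes for each test that it passes.
\end{lemma}

\begin{proof}
A uniformly random $p$ has the first property with probability $1-o(1)$. Fix a test. If $p$ has at least $\sqrt k$ deficient prefixes, then at least $\sqrt k/h$ of them have the same length $\rho$ modulo $h$, where $0\le\rho<h$.

For a fixed $\rho$, reveal the first $\rho$ digits of $p$, and then reveal $h$ digits at a time. Whenever the current prefix is deficient, the next $h$ digits make it impossible to pass with probability at least $2^{-h}$. So the probability that $p$ passes the test and has at least $\sqrt k$ deficient prefixes is at most
\[
h(1-2^{-h})^{\sqrt k/h}\le2^{-k^{2/5}}.
\]
There are at most $2^{k^{1/5}}$ tests, so a union bound completes the proof.
\end{proof}

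Fix such a string $p$. For each $i<w-h$ such that digit $i+1$ of $p$ is $1$, let $u_i$ be the child of $b_{p|i}$ with $b_{(p|i)0}\in D(u_i)$. By Lemma~\ref{lem:binary}(1), the intervals $D(u_i)$ are disjoint, appear in order of increasing $i$, and precede $Q_p$. So at most $tk=Nw/6$ edges join them to $Q_p$. Let $\I$ be the set of those $i$ for which at most $N$ edges join $D(u_i)$ to $Q_p$. Then $|\I|\ge w/6$.

For $i\in\I$, the $2^{h-1}>N$ sets $D(b_{(p|i)\gamma})$ with $\gamma\in\{0,1\}^h$ starting with $0$ are disjoint subsets of $D(u_i)$. Choose one such string $\gamma_i$ for which this set is anticomplete to $Q_p$. Put $R_i=R(p|i,\gamma_i)$ and $S_i=S(p|i,\gamma_i)\subseteq D(u_i)$. Then $R_i$ and $S_i$ have the same neighbors in $Q_p$.

Number the vertices of $Q_p$ by $0,1,\dots$, starting from $b_\emptyset$. Let $\eta(i)$ be the number of $b_{p|i}$, and let $O_i$ be the set of numbers of the neighbors of $S_i$. We have $\eta(i)\in O_i$ because $u_i\in R_i$. Each number lies in at most $t$ sets $O_i$ by Lemma~\ref{lem:unfold}. So Lemma~\ref{lem:select} applies, and we use its notation. Let $I$ be the subpath of $Q_p$ formed by the vertices with number in $J$.

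We choose $i_j\in C_j$ and $p_j\in\{0,1\}^w$ for $j=1,\dots,M$ in turn. By Lemma~\ref{lem:select}(2), the string $p$ passes the test
\[
\big(\min C_j,\ \max C_j+x,\ \{(i_{j'},\gamma_{i_{j'}}):j'<j\}\big).
\]
Since $|C_j|\ge\sqrt k$, there is $i_j\in C_j$ such that $p|i_j$ is not deficient for this test. So some extension $p_j$ of $(p|i_j)\gamma_{i_j}$ passes it.

Let $A_j$ be the path of $\Gamma$ from $b_{p_j|(i_j+x)}$ to $u_{i_j}$. It ends with $R_{i_j}$, and it lies both in $S_{i_j}$ and in $Q_{p_j}[\min C_j,\max C_j+x]$. For $j'<j$ we have $p_j|i_{j'}=p|i_{j'}$. As $p_j$ passes the test, $A_j$ is anticomplete to $S_{i_{j'}}$, and hence to $A_{j'}$. Moreover $A_1<\dots<A_M<I$. By Lemma~\ref{lem:select}(1), the path $A_j$ has a neighbor in $I$, and all such neighbors have their number in $J_j$.

Finally, trim $A_j$ so that it starts at its last vertex in the layer of $b_{p_j|(i_j+x)}$ and stops at its first vertex with a neighbor in $I$. By Lemma~\ref{lem:binary}(2) and the choice of $\gamma_{i_j}$, the $x-h$ vertices $b_{p_j|i}$ with $i_j+h\le i<i_j+x$ remain on $A_j$. We now have a comb, and Lemma~\ref{lem:comb} gives
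\[
\lip(G)\ge M(2(x-h)-1)\ge Mx>k .
\]
This contradiction proves Theorem~\ref{th:main}, with $c_1=10^{-5}/2$. \qed

\section{Proof of Theorem~\ref{th:upper}}\label{sec:upper}

In this section all implied constants are absolute. Let $Y\ge1$ and $K\ge2$ be integers, to be chosen in Subsection~\ref{sec:final}, and let $w=2^Y$. We first define a word over the alphabet $[w]$. From it we build a graph $G_0$ with short induced paths, which we then modify to create a long path.

\subsection{The word}

Put $z_0=0$ and $s_0=2$. For $e\ge1$, put $z_e=2^{1+e(e-1)/2}$ and $s_e=z_e/2$. Then $\nu_e=(z_{e+1}-z_e)/s_e$ is an integer, and $\nu_e\le2^{e+1}$. The \emph{depths of stage $e$} are the integers $z_e+js_e$ with $0\le j<\nu_e$ that are smaller than $Y$. We also call $Y$ a depth. The number $c$ of non-empty stages satisfies $z_{c-1}<Y$, so
\begin{equation}\label{eq:c}
c\le\sqrt{2\log Y}+2 .
\end{equation}

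For each depth $y$, divide $[w]$ into $2^y$ equal intervals, called \emph{blocks}. The \emph{children} of a block are the blocks of the next depth that it contains. A block of stage $e$ has at most $2^{s_e}$ children. A block is \emph{major} if it is a singleton or its depth is some $z_e$. For $a<b$, let $X(a,b)$ be the smallest block containing $a$ and $b$, and let $X^*(a,b)$ be the smallest major block containing them.

For a singleton, put $V(\{a\})=W(\{a\})=a$. For a block $X$ with children $X_1<\dots<X_r$, define the words
\begin{align*}
U(X)&=V(X_1)\cdots V(X_r),\\
V(X)&=\begin{cases}U(X)\,U(X)^\rev&\text{if $X$ is major,}\\ U(X)&\text{otherwise,}\end{cases}\\
W(X)&=W(X_1)\cdots W(X_r)\;U(X)^\rev\;V(X).
\end{align*}
Let $W=W([w])$. If $X$ has stage $e$, then each letter occurs at most $2^{c-e}$ times in each of $U(X)$ and $V(X)$. So the number of occurrences of a letter in $W$ is at most
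\begin{equation}\label{eq:N}
1+\sum_{e<c}\nu_e\cdot2\cdot2^{c-e}\le N:=1+4c\,2^c .
\end{equation}
By induction, $V(X)$ and $W(X)$ both use exactly the letters of $X$, and their first occurrences come in increasing order.

\begin{lemma}\label{lem:word}
Let $a<b$ be letters and let $F$ be a factor of $W$.
\begin{enumerate}
\item If $F$ contains the first occurrence of $b$ and avoids $a$, then all its letters lie in $X(a,b)$.
\item If $F$ contains $b$ and a letter outside $X^*(a,b)$, then it contains $a$.
\item If $F$ contains $a$ and a letter $b'>b$ of $X^*(a,b)$, then it contains $b$.
\item If the two ends of $F$ are $a$ and $b$, in either order, and these letters occur nowhere else in $F$, then all its letters lie in $X(a,b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $X=X(a,b)$. The first occurrence of $b$ lies in the factor $W(X)$. Within this factor it is preceded by the first occurrence of $a$, and followed by an occurrence of $a$ in $U(X)^\rev$.

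Now let $X$ be any major block. Then $V(X)$ is a palindrome. Expanding the definitions writes $W$ as a concatenation of letters outside $X$ and of words $V(X)$ and $W(X)$, which we call \emph{copies of $X$}. Since $W(X)$ ends with $V(X)$, we have the following property.
\begin{itemize}
\item[$(*)$] When a copy of a major block is read from either end, all letters of the block appear, and they first appear in increasing order.
\end{itemize}

Take $X=X^*(a,b)$. By $(*)$, every occurrence of a letter of $X$ larger than $a$ has an occurrence of $a$ on each side within its copy of $X$. This proves (2). It also allows us to assume in (3) and (4) that $F$ lies in one copy of $X$.

Let $B_1<\dots<B_r$ be the maximal major blocks properly contained in $X$. A copy of $X$ is a concatenation of copies of the blocks $B_i$ in which consecutive indices differ by at most one. Indeed, for a non-major block $X'=B_i\cup\dots\cup B_j$, induction shows that $V(X')$ and $W(X')$ are such concatenations, starting with $B_i$ and ending with $B_j$. The claim for $X$ then follows from the definitions.

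Let $a\in B_i$ and $b\in B_j$. Then $i<j$ by the minimality of $X$. In (3), we have $b'\in B_{j'}$ for some $j'\ge j$. On the way from $a$ to $b'$, the factor either crosses a whole copy of $B_j$, or enters such a copy and reaches $b'$ inside it. In both cases it meets $b$, by $(*)$.

In (4), the interior of $F$ contains no whole copy of $B_i$ or $B_j$. So $F$ only uses letters of $B_i\cup\dots\cup B_j\subseteq X(a,b)$.
\end{proof}

\subsection{The ribbed tree}

We place the $q$-th letter of $W$ at \emph{position} $2q$. Other positions carry no letter. Let $\eta(a)$ be the position of the first occurrence of $a$, and put $\eta(w+1)=2|W|+2$.

For $a=w,\dots,1$ we construct a rooted tree $T_a$, in which every node has a position, in three steps.
\begin{itemize}
\item Start with a path with positions $\eta(a),\eta(a)+1,\dots,\eta(a+1)-1$, rooted at its first node.
\item If $a=w$, append a node of position $\eta(w+1)$, called a \emph{fork}, and give it two children of position $\eta(w+1)-1$. If $a<w$, repeat the following $K$ times: attach a copy of $T_{a+1}$ below every leaf, and then give every new leaf a child of position $\eta(a+1)-1$.
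\item Attach below every leaf a path with positions $\eta(a+1)-2,\eta(a+1)-3,\dots,\eta(a)$.
\end{itemize}

Let $T=T_1$. Each of its root-to-leaf paths contains $K^{w-1}$ forks, so $T$ has $2^{K^{w-1}}$ leaves. The \emph{letter} of a node is the letter at its position, if there is one. Positions change by exactly one along each edge of $T$. So the letters met by a path of $T$ are exactly those of a factor of $W$.

The copies of $T_a$ in $T$ are the \emph{$a$-zones}. They partition the nodes of position at least $\eta(a)$. The root of a zone is its \emph{hub} and the leaves of a zone are its \emph{exits}. In an $a$-zone, these are exactly the nodes of position $\eta(a)$. We write $Z(u)$ for the zone with hub $u$. A node that has a letter and is not a hub is a \emph{marker}.

The graph $G_0$ is obtained from $T$ by joining each marker with letter $a$ to the hub of the $a$-zone containing it. The new edges are called \emph{ribs}. We will use two immediate facts.
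\begin{itemize}
\item[(Z1)] A hub $u$ is adjacent to every other node of $Z(u)$ with the same letter.
\item[(Z2)] An edge leaving $Z(u)$ is the tree edge above $u$, a tree edge below an exit, or a rib to a hub with a smaller letter than $u$.
\end{itemize}

\subsection{Induced paths in the ribbed tree}

Let $P$ be an induced path of $G_0$, read from left to right. A hub $u$ on $P$ \emph{dives to the right} if one of the next two vertices of $P$ has a larger position than $u$. If $u$ does not dive to the right, then its successor, if any, is either its parent or an exit of $Z(u)$. In the latter case the next vertex, if any, is the child of that exit.

Diving to the left is defined symmetrically. An induced path is \emph{free} if no hub dives on it. These notions are close to the special sources of \cite{DR}.

\begin{lemma}\label{lem:free}
The positions met by a free path form an interval. If all its letters lie in a block $X$, then it has $O(K|X|)$ hubs and $O((N+K)|X|)$ vertices.
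\end{lemma}

\begin{proof}
Every rib on a free path joins a hub to one of its exits, which has the same position. This gives the first statement.

Every edge of $G_0$ joins a node to one of its ancestors. If both neighbors of a vertex on the path were its ancestors, they would be its parent and its hub, and this hub would dive. So a free path is the union of two free paths that descend in $T$.

A descending free path can enter an $a$-zone only at its hub, and it then moves to an exit and leaves. So it meets positions larger than $\eta(a)$ in at most one $a$-zone, the one where it starts. Within an $a$-zone, a root-to-leaf path has at most $2K$ nodes at each of the positions $\eta(a+1)-1$ and $\eta(a+1)$, and two nodes at each smaller position.

Hence a free path has at most $4K$ vertices at each position of the form $\eta(a)-1$ or $\eta(a)$, and at most $4$ at every other position. If its letters lie in $X$, then it meets $O(|X|)$ positions of the first kind, and $O(N|X|)$ positions in all by \eqref{eq:N}.
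\end{proof}

We will use the next lemma together with its mirror image.

\begin{lemma}\label{lem:dive}
Let $u$ be a hub with letter $a$ that dives to the right on an induced path $P$. Let $u'$ be the first hub after $u$ with a letter smaller than $a$. Let $P'$ be the part of $P$ strictly between $u$ and $u'$, or all of $P$ after $u$ if $u'$ does not exist.
\begin{enumerate}
\item The path $P'$ lies in $Z(u)$, and only its first vertex can have letter $a$.
\item The block $X^*(a,b)$ is the same for all letters $b>a$ met by $P'$.
\item If $u'$ exists, then it is reached by a rib, it dives to the left, and $P'$ contains no hub.
\end{enumerate}
\end{lemma}

\begin{proof}
The successor of $u$ lies in $Z(u)$, and if it is an exit then $P$ continues to its parent. By (Z1), no later vertex of $P$ in $Z(u)$ has letter $a$. In particular none is an exit. So by (Z2), the path can only leave $Z(u)$ along a rib to $u'$. This proves (1) and the first two claims of (3).

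For (2), delete the first vertex of $P'$ if it has letter $a$, and cut the rest at its ribs. This gives paths of $T$ that avoid the letter $a$. If one of them met letters $b,b'>a$ with $X^*(a,b)\subsetneq X^*(a,b')$, then $b'\notin X^*(a,b)$, contradicting Lemma~\ref{lem:word}(2). Moreover, two consecutive paths share the letter of a hub of $P'$, which is larger than $a$. This proves (2).

Finally, suppose that $u'$ exists and that $P'$ contains a hub. Let $v$ be the last hub of $P'$, and let $a'<a<b$ be the letters of $u',u,v$. The mirror image of (2), applied to $u'$, gives $b\in X^*(a',a)$. The vertices strictly between $v$ and $u'$, together with $v$ if $P$ leaves $v$ by a tree edge, form a path of $T$ that meets $a'$ and $b$. By Lemma~\ref{lem:word}(3), one of these vertices has letter $a$. It comes after $v$, which contradicts (1).
\end{proof}

\begin{lemma}\label{lem:G0}
Every induced path $P$ of $G_0$ has $O(Kw)$ hubs and $O((N+K)w)$ vertices.
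\end{lemma}

\begin{proof}
A \emph{right anchor} is a hub that dives to the right and is followed by no hub with a smaller letter. By Lemma~\ref{lem:dive}(1), all vertices after a right anchor lie in its zone. \emph{Left anchors} are defined symmetrically. No left anchor comes strictly after a right anchor, since each would lie in the zone of the other. We also have the following property and its mirror image.
\begin{itemize}
\item[$(\dagger)$] If a hub $u$ dives to the right and is not a right anchor, then the next hub on $P$ is a left anchor.
\end{itemize}
Indeed, by Lemma~\ref{lem:dive}(3) the next hub $u'$ has a smaller letter than $u$ and dives to the left. If $u'$ were not a left anchor, the mirror image of the same item would show that $u$ has a smaller letter than $u'$.

Consider the subpath from the last left anchor to the first right anchor, using the corresponding end of $P$ if either is missing. By $(\dagger)$ it is free, so it satisfies the required bounds by Lemma~\ref{lem:free}. By symmetry, it remains to bound the part of $P$ after the first right anchor.

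Let $u_1,\dots,u_q$ be the right anchors in order, with letters $a_1<\dots<a_q$. Let $P_i$ run from the successor of $u_i$ to $u_{i+1}$, or to the end of $P$ if $i=q$. Split $P_i$ into the part $P_i'$ before its first hub and the remaining part $P_i''$. The path $P'_i$ has no hub, so it is free. By $(\dagger)$, the only possible dive within $P_i$ is a dive of its first hub to the left. So $P''_i$ is free as well, and Lemma~\ref{lem:free} gives the required bounds for $P_q$.

Let $i<q$ and $X_i=X(a_i,a_{i+1})$. We claim that all letters of $P_i$ lie in $X_i$. The positions of $P_i''$ form an interval that contains $\eta(a_{i+1})$ and avoids the letter $a_i$. So its letters lie in $X_i$, by Lemma~\ref{lem:word}(1). In particular, the first hub $v$ of $P_i$ has a letter $b\in X_i$, and $b>a_i$. There are two cases.
\begin{itemize}
\item If $v$ does not dive to the left, then $P_i$ is free. The same argument applies to $P_i$, after deleting its first vertex if that vertex has letter $a_i$.
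\item If $v$ dives to the left, extend $P_i'$ by $v$ if $P$ reaches $v$ by a tree edge. By Lemma~\ref{lem:dive}, applied to $u_i$ and to $v$, this is a path of $T$ whose ends have letters $a_i$ and $b$, and whose other vertices have neither letter. Its positions therefore lie between those of its ends. By Lemma~\ref{lem:word}(4), its letters lie in $X(a_i,b)\subseteq X_i$.
\end{itemize}
This proves the claim. By Lemma~\ref{lem:free}, it now suffices to show that $\sum_{i<q}|X_i|=O(w)$.

Fix a stage $e$, and let $i$ be the first index, if any, such that $X_i$ has stage $e$. The block $X^*(a_i,a_{i+1})$ has size $w2^{-z_e}$. By Lemma~\ref{lem:dive}(2), it contains $a_j$ for all $j\ge i$. The blocks of stage $e$ inside it have total size at most $\nu_ew2^{-z_e}$. Each of them equals $X_j$ for at most $2^{s_e}$ indices $j$, because $a_{j+1}$ lies in a later child of $X_j$ than $a_j$ does. Hence
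\[
\sum_{i<q}|X_i|\le w\sum_{e\ge0}\nu_e2^{s_e-z_e}\le w\Big(4+\sum_{e\ge1}2^{e+1-z_e/2}\Big)=O(w).\qedhere
\]
\end{proof}

\subsection{Concluding the proof}\label{sec:final}

Let $n$ be large, $\ell=\log^{(2)}n$ and $\lambda=\log^{(4)}n$. Take $K=\lceil2^{\sqrt\lambda}\rceil$, and let $w=2^Y$ be the least power of two with $(w-1)\sqrt\lambda\ge\ell$. Then $K^{w-1}\ge\log n$, so $T$ has at least $n$ leaves. Also $w=O(\ell/\sqrt\lambda)$ and $\log Y\le\lambda$. By \eqref{eq:c} and \eqref{eq:N}, we have $N=O(\sqrt\lambda\,2^{\sqrt{2\lambda}})$. With Lemma~\ref{lem:G0}, this gives
\begin{equation}\label{eq:final}
Kw=o(\Phi(n))\qquad\text{and}\qquad\lip(G_0)=O(\Phi(n)).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:upper}(1)]
Consider a closed walk around $T$ that traverses each edge once in each direction. Form a cycle $C$ following this walk, with two consecutive vertices for each visit of a marker and one vertex for each visit of any other node. We call these vertices \emph{copies} of the node.

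A \emph{port} is the set of copies of a hub or of a node of odd position. It has two elements, except at the root, where it has one. We obtain $G$ from $C$ as follows.
\begin{itemize}
\item Join the two vertices of each port of size two.
\item For each visit of a marker, join its two copies to the two copies of its hub by a matching. If the hub is the root, add just one such edge.
\item Replace each edge of $C$ by a path with $g$ edges.
\end{itemize}
The graph $G$ is Hamiltonian and has at least $n$ vertices. The subdivision vertices have degree two, and deleting them leaves a forest. So $G$ is $2$-degenerate and has girth at least $g$.

Divide the vertices outside the ports into \emph{regions}. The region of a marker or fork consists of its copies and the subdivision vertices on the edges of $C$ incident to them. Each edge of $T$ incident to a hub gives one more region, formed by the subdivision vertices on its two traversals. Distinct regions are anticomplete, and so are distinct ports. Every region has $O(g)$ vertices and has neighbors in at most three ports.

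Let $P$ be an induced path of $G$. Since ports are cliques, $P$ meets each of them in a subpath. Let $\pi_1,\dots,\pi_r$ be the ports it meets, in order, and let $\sigma_i$ be the region it uses between $\pi_i$ and $\pi_{i+1}$. Then $|P|=O(g(r+1))$.

If $\sigma_i=\sigma_j$ with $i<j$, then $j=i+1$, as this region touches at most three ports. In that case we drop $\pi_{i+1}$ from the list. At least $r/2$ ports remain, and they are linked by distinct regions. These ports and regions correspond to a path $P_0$ of $G_0$.

We claim that the interior of $P_0$ is induced. Every edge of $T$ has an end of odd position, which has degree two in $G_0$. So a chord would be a rib, from a marker $v$ to a hub $u$. The neighbors of $v$ on $P_0$ are then its two neighbors in $T$, and the port of $u$ was not dropped. Hence $P$ crosses the region of $v$ directly between the other two ports, and so passes along both copies from one visit of $v$. One of them is adjacent to a copy of $u$ on $P$, which gives a chord of $P$. This contradiction proves the claim.

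Thus $r/2\le\lip(G_0)+2$, and $\lip(G)=O(g\,\Phi(n))$ by \eqref{eq:final}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:upper}(2)]
For $d<8$ this follows from (1). So let $d\ge8$ and $s=\lfloor(d-5)/3\rfloor$. Deleting the hubs and forks from $T$ leaves a disjoint union of paths, which we call \emph{threads}. Cut each thread into segments of $s$ nodes and at most one shorter segment. Contracting all segments turns $G_0$ into a graph $G'$ and $T$ into a spanning tree $T'$ of $G'$. Every edge of $G'$ joins a node of $T'$ to an ancestor, and every node is adjacent to at most $s+1$ of its ancestors.

Let $G$ be obtained from $G'$ by replacing each vertex with a triangle and each edge with a complete join. Ordering the vertices from the root down shows that $G$ has degeneracy at most $3(s+1)+2\le d$. A walk around $T'$ visits each node at most three times, so it gives a path of order at least $n$ in $G$. An induced path of order at least three meets each of the triangles at most once, so $\lip(G)\le\max\{2,\lip(G')\}$.

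Let $P'$ be an induced path of $G'$. Undo the contractions on $P'$, and take a shortest path $P$ within the resulting subset of $V(G_0)$ between the sets corresponding to the two ends of $P'$. Then $P$ is induced and meets the set corresponding to every vertex of $P'$. By Lemma~\ref{lem:G0}, the path $P'$ therefore has $O(Kw)$ hubs.

Any two forks are separated in $T$ by a hub. So a subpath of $P'$ without hubs contains at most one fork and meets at most two threads. Consequently, all but $O(Kw)$ vertices of $P'$ are segments of $s$ nodes with two neighbors on $P'$, neither of which is a hub. The path $P$ traverses each such segment from end to end. By \eqref{eq:final},
\[
|P'|\le\frac{\lip(G_0)}s+O(Kw)=O\Big(\frac{\Phi(n)}d\Big)
\]
when $n$ is large enough in terms of $d$.
\end{proof}

\section{Open problems}\label{sec:open}

Corollary~\ref{cor:tight} leaves only a constant factor undetermined. Does $f_\C(n)/\Phi(n)$ converge for these classes?

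Our bounds require $n$ to be large in terms of $t$. The opposite regime, where the excluded induced path is fixed and the clique number grows, is studied in \cite{CCKM}. It would be interesting to have tight bounds when $t$ grows with $n$.

Finally, it is shown in \cite{DER} that excluding an ordered half-graph along the path forces an induced path of order $(\log^{(3)}n)^{1/3-o(1)}$. This hypothesis allows large bicliques, so Lemma~\ref{lem:unfold} does not apply. Does it still force an induced path of order $(\log^{(2)}n)^{\Omega(1)}$?

\end{document}
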